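\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{\bf Infinitely Many Sinks, Robust Tangencies and Infinite Attractors for Non-Archimedean H\'enon Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent For every prime $p$ and every $d\geq3$ we construct H\'enon maps of degree $d$ with infinitely many sinks in $\QQ_p^2$. In large degree this behavior is generic in an open set of maps, over every non-Archimedean local field of characteristic other than $2$. We also describe the attractors of quadratic maps. This shows that degree $3$ is optimal for odd $p$, and proves a conjecture of Allen, DeMark and Petsche.
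\end{abstract}

\section{Introduction}

In 1976 H\'enon \cite{H} proposed to study chaotic dynamics through the maps
\begin{equation}\label{henon}
f(x,y)=(P(x)+by,\;x),\qquad b\neq0,
\end{equation}
with $P$ a real quadratic polynomial. The formula makes sense over any field $K$ with an absolute value, and we call $f$ a \emph{H\'enon map of degree $d$} when $\deg P=d\geq2$. A \emph{sink} of $f$ is a periodic orbit in $K^2$ whose two multipliers have absolute value less than $1$.

By the work of Fatou and Julia, a complex polynomial of degree $d$ has at most $d-1$ attracting cycles in $\CC$. There is no such bound in dimension two. Newhouse \cite{N1,N2} found open sets of real surface diffeomorphisms in which tangencies between stable and unstable manifolds cannot be removed, and in which the generic map has infinitely many sinks. In 1997 Buzzard \cite{Bu} did the same for polynomial automorphisms of $\CC^2$ of large degree, and Biebler \cite{Bi} later reached low degree in $\CC^3$.

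The one-dimensional bound has a non-Archimedean version: Benedetto, Ingram, Jones and Levy \cite{BIJL} proved it over $\CC_p$ when $p>d$. Some restriction is needed, since $x^p$ has infinitely many attracting cycles in $\CC_p$, although only finitely many lie in a given finite extension of $\QQ_p$. In dimension two, Arrowsmith and Vivaldi \cite{AV} constructed $p$-adic horseshoes, and Allen, DeMark and Petsche \cite{ADP} studied the quadratic H\'enon family. To our knowledge it has remained open whether Newhouse's phenomenon has a $p$-adic counterpart. No H\'enon map with infinitely many sinks was known over a non-Archimedean local field, nor over $\CC_p$ with $p>d$.

Newhouse's method meets an obstacle here. It needs two Cantor sets whose dimensions add up to at least $1$, while $d$ branches that expand by a factor at least $p$ give dimension at most $\log d/\log p$. Our first result holds nevertheless for all primes.

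\begin{maintheorem}\label{TA}
For every prime $p$ and every $d\geq3$ there is a H\'enon map of degree $d$ over $\QQ_p$ with infinitely many sinks in $\QQ_p^2$.
\end{maintheorem}

We work on a curve of maps that all have a homoclinic tangency at a saddle, with multipliers $\lambda$ and $\sigma$. A second tangency appears when $\lambda^m\sigma^n$ is close to a certain constant. Over the reals this source of tangencies and sinks goes back to Gavrilov, Gonchenko and Shilnikov \cite{GaS,GoS}; see also \cite{BMP}. There it is driven by the variation of $\log|\lambda|/\log|\sigma|$, which is locally constant over $\QQ_p$. We use instead that the powers of a $p$-adic unit of infinite order are dense in an open subgroup of $\ZZ_p^\times$. Theorem \ref{TA} follows by Baire's theorem from the next statement.

\begin{theorem}\label{T1}
For every prime $p$ and every $d\geq3$ there is an analytic family $(f_t)_{t\in\ZZ_p}$ of H\'enon maps of degree $d$ over $\QQ_p$ such that, for each $n$, the set of $t$ for which $f_t$ has a sink of least period at least $n$ is open and dense in $\ZZ_p$.
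\end{theorem}

Our second goal concerns open sets of maps. From now on \emph{local field} means non-Archimedean local field. It has a uniformizer $\pi$ and a residue field $\FF_q$, and we normalize $|\pi|=1/q$. H\'enon maps of degree $d$ are topologized by their coefficients, and $J(f)$ is the set of points of $K^2$ with bounded two-sided orbit.

\begin{definition}
A tangency of $f$ is an orbit in $J(f)$ carrying a nonzero tangent vector whose images under $Df^n$ tend to $0$ as $n\to\pm\infty$. It is homoclinic if the orbit converges to the same fixed point in both directions.
\end{definition}

A map with a tangency is not uniformly hyperbolic on $J(f)$. So the next theorem shows in particular that hyperbolicity is not dense.

\begin{maintheorem}\label{TB}
Let $K$ be a local field of characteristic other than $2$, and let $e\geq1$ be an integer. For every large enough $d$ there is a nonempty open set $\cU$ of H\'enon maps of degree $d$ over $K$, with $|b|=|\pi|^e$, such that:
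\begin{itemize}
\item[(a)] every map in $\cU$ has a tangency;
\item[(b)] the maps with a homoclinic tangency are dense in $\cU$;
\item[(c)] the maps with infinitely many sinks are residual in $\cU$.
\end{itemize}
\end{maintheorem}

The proof uses an ultrametric substitute for Newhouse's gap lemma, and it passes from a model to a polynomial by approximation, as in \cite{Bu}. One Cantor set is made fat by excluding only a small neighborhood of a singular point, and a fixed horseshoe supplies the other. Moreira, Pacifico and Roma\~na \cite{MPR} use the same device to bound the dimension of Lorenz attractors.

Finally we turn to degree two, over a local field with $q$ odd. Every quadratic H\'enon map is then affinely conjugate to
$$\varphi(x,y)=(a+by-x^2,\;x).$$
When $|a|\leq1$ and $|b|<1$, the set $J(\varphi)$ is an attractor \cite{ADP}. Allen, DeMark and Petsche conjectured that over every such field it is infinite for some $(a,b)$ in this region. They proved this for $\QQ_3$: if $b=3$ and $a\equiv2 \pmod 9$, the attractor is infinite and minimal, and nearby orbits equidistribute on it. They also asked for attractors of this kind for all odd primes. Parts (b) and (c) below prove the conjecture and provide such attractors. Part (a) shows that Theorem \ref{TA} fails for $d=2$ and odd $p$.

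\begin{maintheorem}\label{TC}
Let $K$ be a local field with $q$ odd.
\begin{itemize}
\item[(a)] The map $\varphi$ has at most one sink.
\item[(b)] Let $|a|\leq1$ and $|b|<1$. If every cycle of $x\mapsto\bar a-x^2$ in $\FF_q$ contains $0$, then $J(\varphi)$ is a sink. Otherwise $J(\varphi)$ consists of a finite, nonzero number of analytic discs and at most one sink, and it has Hausdorff dimension $1$. The second case occurs whenever $|a|<1$.
\item[(c)] Let $K=\QQ_p$, $|b|<1$ and $a+(1-b)^2/4\equiv p\pmod{p^2}$. Put $B=(-\frac12+p\ZZ_p)^2$. Then $\varphi(B)\subset B$, and on $\Lambda=\bigcap_{n\geq0}\varphi^n(B)$ the map $\varphi$ is conjugate to $x\mapsto x+1$ on $\ZZ_p$. Every forward orbit in $B$ equidistributes to the unique invariant probability measure on $\Lambda$.
\end{itemize}
\end{maintheorem}

Our arguments do not cover fields of characteristic $2$ or of residue characteristic $0$. We also do not know whether the degree in Theorem \ref{TB} can be chosen independently of $K$.

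\subsection{Organization of the paper}
Section \ref{S2} introduces folded families, codes their orbits, and produces sinks from tangencies. Theorems \ref{T1} and \ref{TA} are proved in Section \ref{S3}, and Theorem \ref{TB} in Section \ref{S4}. Section \ref{S5} treats quadratic maps.

\section{Preliminary results: folded families}\label{S2}

In this section $K$ is a complete non-Archimedean field of characteristic other than $2$, and $\cO=\{x\in K:|x|\leq1\}$. We write orbits of \eqref{henon} as $(x_n,x_{n-1})$, where
\begin{equation}\label{rec}
x_{n+1}=P(x_n)+bx_{n-1}.
\end{equation}
Tangent vectors along an orbit correspond in the same way to solutions of
\begin{equation}\label{lin}
y_{n+1}=P'(x_n)y_n+by_{n-1}.
\end{equation}
By the implicit function theorem, a sink persists, with the same least period, under small changes of the coefficients.

\subsection{Power series}
The Tate algebra $K\la t_1,\dots,t_r\ra$ consists of the power series whose coefficients tend to $0$. It is complete for the norm $\|F\|$, the largest absolute value of a coefficient. We write $O(\delta)$ for a series of norm at most $\delta$; \emph{there is no implied constant}. Series of norm at most $1$ can be substituted for the variables, and then $\|F(u)-F(u')\|\leq\|F\|\,\|u-u'\|$. Partial derivatives do not increase the norm.

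If $\theta<1$, the series $1+O(\theta)$ form a multiplicative group. Thus relative errors do not accumulate in products, however long. We also need the following consequence of Hensel's lemma.
\begin{itemize}
\item[(H)] If $F_n\to F$ in $K\la t_1\ra$ and $F$ has a simple zero in $\cO$, then for large $n$ the series $F_n$ have zeros in $\cO$ that converge to it.
\end{itemize}

Let $t$ be a finite, possibly empty, list of parameters ranging over $\cO$. A family of H\'enon maps is \emph{analytic} if $b$ and the coefficients of $P$ lie in $K\la t\ra$, with $b$ and the leading coefficient invertible.

\subsection{Coding of orbits}

\begin{definition}
An analytic family is folded if there are $\theta\in(0,1)$, a finite alphabet $S$ with at least two letters, and constants $\gamma,\kappa,c_s,a_s\in K^\times$ such that, for all $s\neq s'$ in $S$:
\begin{itemize}
\item[(F1)] $P(c_s+a_s\xi)=\xi+O(\theta)$ in $K\la t,\xi\ra$;
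\item[(F2)] $P(\gamma z)=P(0)+\kappa z^2+O(1)$ in $K\la t,z\ra$, and $|4\kappa|\geq1/\theta$;
\item[(F3)] $|a_s|\leq\theta\min\{1,|c_s|,|c_s-c_{s'}|\}$ and $|\gamma|\leq\min\{1,|c_s|\}$;
\item[(F4)] $\|b\|\leq\theta$ and $\|bc_s\|\leq1$.
\end{itemize}
A letter $s$ is inner if $|c_s|\leq1$.
\end{definition}

So $P$ expands each disc $c_s+a_s\cO$ onto $\cO$ and has a fold near $0$. Fix a folded family. By (F1) and the contraction principle, $P$ has inverse branches
$$g_s(y)=c_s+a_s\,(y+O(\theta))\in K\la t,y\ra,\qquad P(g_s(y))=y.$$
Their divided differences satisfy
\begin{equation}\label{divdiff}
g_s(y)-g_s(y')=G_s(y,y')(y-y'),\qquad G_s=a_s(1+O(\theta)).
\end{equation}
We find orbits by a contraction on sequences, as in the anti-integrable limit of \cite{AA}.

\begin{lemma}\label{L-orbits}
Let $I\subset\ZZ$ be an interval, finite or not, and let $(s_n)_{n\in I}$ be letters, all inner except possibly the one at $\min I$. At each integer adjacent to $I$ prescribe a boundary value $x_n=O(1)$, in a Tate algebra containing $K\la t\ra$. Then the system
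\begin{equation}\label{system}
x_n=g_{s_n}(x_{n+1}-bx_{n-1}),\qquad n\in I,
\end{equation}
has a unique solution with $x_n=c_{s_n}+O(|a_{s_n}|)$, and it satisfies \eqref{rec} on $I$.

If two such solutions $x,x'$ use the same letters for $|n-j|\leq r$, then $\|x_j-x_j'\|\leq\theta^{r+1}$. The same holds if this window is cut short by a common boundary value.
\end{lemma}

\begin{proof}
For sequences of the stated form, (F4) gives $\|x_{n+1}-bx_{n-1}\|\leq1$. So the right side of \eqref{system} maps the set of these sequences to itself, and by \eqref{divdiff} it is a $\theta$-contraction for the supremum norm. Applying $P$ gives \eqref{rec}.

On the window, $\delta_n=x_n-x_n'$ satisfies both $\|\delta_n\|\leq\theta$ and $\|\delta_n\|\leq\theta\max\|\delta_{n\pm1}\|$. At a common boundary value $\delta_n=0$. Use the second inequality $r$ times, and then the first.
\end{proof}

A \emph{past} is a sequence $\alpha=(\alpha_1,\alpha_2,\dots)$ of inner letters. A \emph{future} is a sequence $\omega=(\omega_1,\omega_2,\dots)$ with $\omega_n$ inner for $n\geq2$. Take the boundary value $x_0=\gamma z$. Solve \eqref{system} for $n\geq1$ with $s_n=\omega_n$, and for $n\leq-1$ with $s_n=\alpha_{-n}$. Put
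$$X^+_\omega=x_1,\qquad X^-_\alpha=x_{-1}.$$
These elements of $K\la t,z\ra$ describe a stable and an unstable curve. They depend continuously on $\omega$ and $\alpha$, by Lemma \ref{L-orbits}.

\begin{lemma}\label{L-diff}
Suppose that two futures $\omega,\omega'$, respectively two pasts $\alpha,\alpha'$, have the same first $k\geq0$ letters, followed by letters $s\neq s'$. Then
\begin{align*}
X^+_\omega-X^+_{\omega'}&=(c_s-c_{s'})\,a_{\omega_1}\cdots a_{\omega_k}\,(1+O(\theta)),\\
X^-_\alpha-X^-_{\alpha'}&=(c_s-c_{s'})\,(-b)^k\,a_{\alpha_1}\cdots a_{\alpha_k}\,(1+O(\theta)).
\end{align*}
\end{lemma}

\begin{proof}
For futures put $\delta_j=x_j-x_j'$. Then $\delta_0=0$ and $\delta_j=G_j(\delta_{j+1}-b\delta_{j-1})$ for $1\leq j\leq k$, where $G_j=a_{\omega_j}(1+O(\theta))$ is the divided difference \eqref{divdiff} at the two arguments occurring in \eqref{system}. For pasts put $\delta_j=x_{-j}-x'_{-j}$. Then $\delta_j=G_j(\delta_{j-1}-b\delta_{j+1})$ with $G_j=a_{\alpha_j}(1+O(\theta))$. By induction $\delta_j=Q_j\delta_{j+1}$, where $Q_0=0$ and
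\begin{equation}\label{Q}
Q_j=\frac{G_j}{1+bG_jQ_{j-1}}\ \ \text{(futures)},\qquad
Q_j=\frac{-bG_j}{1-G_jQ_{j-1}}\ \ \text{(pasts)}.
\end{equation}
Hence
\begin{equation}\label{product}
\delta_1=Q_1\cdots Q_k\,\delta_{k+1}.
\end{equation}
The denominators in \eqref{Q} are $1+O(\theta)$, and $\delta_{k+1}=(c_s-c_{s'})(1+O(\theta))$ by (F3).
\end{proof}

\subsection{Tangencies and sinks}
The two halves of the solution fit together into an orbit at the zeros of
$$\Phi_{\alpha,\omega}=P(\gamma z)+bX^-_\alpha-X^+_\omega .$$
By (F2), $\Phi_{\alpha,\omega}$ has the form required in the next lemma. Derivatives and critical points refer to the variable $z$.

\begin{lemma}\label{L-crit}
Let $F\in K\la t,z\ra$ satisfy $F(z)=F(0)+\kappa z^2+O(1)$. Then $F$ has a unique critical point $z_F\in K\la t\ra$ of norm at most $1$, and $\|z_F\|\leq\theta$. If $\|h\|\leq1$, the critical value $V(F)=F(z_F)$ satisfies
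$$V(F+h)=V(F)+h(z_F)+O(\theta\|h\|^2).$$
\end{lemma}

\begin{proof}
Write $F'=2\kappa z+E$ with $\|E\|\leq1$. The critical point is the fixed point of the $\theta$-contraction $z\mapsto-E(z)/(2\kappa)$. This also shows that $\Delta=z_{F+h}-z_F$ has norm at most $\|h\|/|2\kappa|$. The Taylor series of $F$ at $z_F$ has no linear term, and its higher coefficients have norm at most $|\kappa|$. Therefore
$$\|F(z_F+\Delta)-F(z_F)\|\leq\frac{\|h\|^2}{|4\kappa|},\qquad
\|h(z_F+\Delta)-h(z_F)\|\leq\frac{\|h\|^2}{|2\kappa|}.$$
Both bounds are at most $\theta\|h\|^2$.
\end{proof}

Write $V_{\alpha,\omega}=V(\Phi_{\alpha,\omega})\in K\la t\ra$. It is continuous in $(\alpha,\omega)$. By uniqueness, all these constructions commute with substitution in the parameters.

\begin{proposition}\label{P-sinks}
Let $(f_t)$ be a folded family with one parameter, and suppose that $V_{\alpha,\omega}(t_0)=0$ with $t_0\in\cO$.
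\begin{itemize}
\item[(a)] The map $f_{t_0}$ has a tangency. It is homoclinic if $\alpha$ and $\omega$ are eventually equal to one and the same letter.
\item[(b)] If the zero is simple, then for large odd $N$ there are parameters $t_N\to t_0$ such that $f_{t_N}$ has a sink of least period $N$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $\Phi=\Phi_{\alpha,\omega}$.

(a) Evaluate the sequences $x_n$ and $y_n=\partial_zx_n$ at $t=t_0$ and $z=z_\Phi(t_0)$. They satisfy \eqref{rec} and \eqref{lin} for $n\neq0$ by construction, and for $n=0$ because $\Phi$ and $\Phi'$ vanish. Also $y_0=\gamma\neq0$. Comparing the boundary values $\gamma z$ and $0$ in Lemma \ref{L-orbits} gives $\|x_n(z)-x_n(0)\|\leq\theta^{|n|}$, so $|y_n|\leq\theta^{|n|}$. If both itineraries end with the letter $s$ repeated, the same lemma shows that $x_n$ converges, as $n\to\pm\infty$, to the constant solution with all letters $s$.

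(b) Let $N=2n+1$. Solve \eqref{system} on $\{1,\dots,N-1\}$ with the letters $\omega_1,\dots,\omega_n,\alpha_n,\dots,\alpha_1$ and the boundary values $x_0=\gamma z$, $x_N=\gamma z'$. By Lemma \ref{L-orbits},
$$x_1\to X^+_\omega(z),\qquad x_{N-1}\to X^-_\alpha(z')$$
in $K\la t,z,z'\ra$ as $N\to\infty$. Define
\begin{align*}
\Phi_N(z)&=P(\gamma z)+b\,x_{N-1}(z,z)-x_1(z,z),\\
\Psi_N(z)&=\gamma P'(\gamma z)+b\,(\partial_{z'}x_{N-1})(z,z)-(\partial_zx_1)(z,z).
\end{align*}
Then $\Phi_N\to\Phi$, $\Psi_N\to\Phi'$ and $\Psi_N=2\kappa z+O(1)$. As in Lemma \ref{L-crit}, $\Psi_N$ has a zero $z_N=O(\theta)$ in $K\la t\ra$, and $z_N\to z_\Phi$. Thus $\Phi_N(z_N)\to V_{\alpha,\omega}$. By (H), $\Phi_N(z_N)$ vanishes at parameters $t_N\to t_0$.

Evaluate at $t=t_N$ and $z=z'=z_N(t_N)$. Since $\Phi_N$ vanishes, $x_0,\dots,x_{N-1}$ extends to a periodic solution of \eqref{rec}. Its least period is $N$, because $|x_0|<|\gamma|\leq|x_j|$ for $0<j<N$.

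The sequences $u_j=\partial_zx_j$ and $w_j=\partial_{z'}x_j$ solve \eqref{lin} for $0<j<N$, and we extend them by \eqref{lin} to $j=N+1$. We have $u_0=w_N=\gamma$ and $u_N=w_0=0$. The vanishing of $\Psi_N$ says that $w_{N+1}=u_1$. So $Df^N$ at $(x_1,x_0)$ acts by
$$(w_1,0)\mapsto(u_1,\gamma)\mapsto(u_{N+1},0).$$
It exchanges two distinct lines, so its trace is $0$. Its determinant is $(-b)^N$, and hence both multipliers have absolute value $|b|^{N/2}<1$.
\end{proof}

\section{Secondary tangencies and proof of Theorem \ref{T1}}\label{S3}

In this section $K=\QQ_p$. We fix $\varepsilon\in p\ZZ_p$ and integers $M,M'>0$ and $\nu\geq2$ such that
\begin{equation}\label{constants}
p\mid M,\qquad \theta:=|\varepsilon/2|=p^{-\nu-1},\qquad |\tau_0-1|=p^{-\nu},
\end{equation}
where $\tau_0=(-4)^M\varepsilon^{4M-M'}$. For odd $p$ take $M=p(p-1)$ and $M'=4M$, let $\nu$ be the $p$-adic valuation of $4^M-1$, and put $\varepsilon=p^{\nu+1}$. For $p=2$ take $M=12$, $M'=52$, $\nu=4$ and $\varepsilon=64/3$, so that $\tau_0=81$.

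\begin{proof}[\textbf{Proof of Theorem \ref{T1}}]
Put $\eta=0$ if $d=3$, and $\eta=(2\varepsilon)^{d+1}$ if $d>3$. Consider the family with parameters $v,t\in\ZZ_p$ given by
\begin{equation}\label{family}
P(x)=\eta x^d+x^3+\frac{x^2-1}{2\varepsilon}+2\varepsilon+4\varepsilon^2v,\qquad b=4\varepsilon^3(1+p^\nu t).
\end{equation}
Take $S=\{+,-,\ell\}$, $\gamma=1$, $\kappa=1/(2\varepsilon)$ and
$$c_\pm=\pm1-\varepsilon,\quad a_\pm=\pm\varepsilon,\qquad c_\ell=-\frac1{2\varepsilon}+2\varepsilon,\quad a_\ell=4\varepsilon^2.$$
The letters $+$ and $-$ are inner. Let $\alpha^\infty=(+,+,\dots)$ and $\omega^\infty=(\ell,+,+,\dots)$.

\begin{claim}\label{C1}
The family \eqref{family} is folded, and there is $v(t)\in\QQ_p\la t\ra$ of norm at most $1$ such that $V_{\alpha^\infty,\omega^\infty}(v(t),t)=0$ identically.
\end{claim}

\begin{proof}
Conditions (F2)--(F4) are immediate, so we check (F1). Write $c_\pm+a_\pm\xi=\pm1+\varepsilon\zeta$ with $\zeta=\pm\xi-1$. At this point $x^3=\pm1+O(\theta)$ and $(x^2-1)/(2\varepsilon)=\pm\zeta+O(\theta)$, so $P=\xi+O(\theta)$. At $x=c_\ell+a_\ell\xi$ we have $\eta x^d=O(\theta)$ and
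$$x^2\Big(x+\frac1{2\varepsilon}\Big)=\frac{1+O(|4\varepsilon^2|)}{4\varepsilon^2}\,(2\varepsilon+4\varepsilon^2\xi)=\frac1{2\varepsilon}+\xi+O(\theta).$$
So again $P=\xi+O(\theta)$.

For the future $\omega^\infty$ we have $x_2=1+O(\theta)$, and hence $x_1=c_\ell+4\varepsilon^2(1+O(\theta))$. Since $P(0)=c_\ell+4\varepsilon^2v$ and $\|b\|\leq\theta|4\varepsilon^2|$, we get
$$\Phi_{\alpha^\infty,\omega^\infty}=(\kappa z^2+z^3+\eta z^d)+4\varepsilon^2\,(v-1+O(\theta)).$$
The first summand has critical point $0$ and critical value $0$. Lemma \ref{L-crit} gives $V_{\alpha^\infty,\omega^\infty}=4\varepsilon^2(v-1+E(v,t))$ with $\|E\|\leq\theta$. Let $v(t)$ be the fixed point of $v\mapsto1-E(v,t)$ in the unit ball of $\QQ_p\la t\ra$.
\end{proof}

Substitute $v=v(t)$. The result is a folded family $(f_t)$ with one parameter, and we show that it has the required property. Let $\alpha^m$ be obtained from $\alpha^\infty$ by changing the letter in position $m+1$ to $-$. Let $\omega^n$ be obtained from $\omega^\infty$ by changing the letter in position $n+2$ to $-$. By Lemma \ref{L-diff},
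\begin{equation}\label{h}
\begin{aligned}
h_m^-&:=b\,(X^-_{\alpha^m}-X^-_{\alpha^\infty})=-2b\,(-b\varepsilon)^m(1+O(\theta)),\\
h_n^+&:=X^+_{\omega^n}-X^+_{\omega^\infty}=-8\varepsilon^{n+2}(1+O(\theta)).
\end{aligned}
\end{equation}

\begin{claim}\label{C2}
There are $\lambda=-b\varepsilon(1+O(\theta))$ and $\sigma=\varepsilon^{-1}(1+O(\theta))$ in $\QQ_p\la t\ra$ such that $\lambda^{-m}h_m^-$ and $\sigma^nh_n^+$ converge in $\QQ_p\la t,z\ra$.
\end{claim}

\begin{proof}
By \eqref{product}, $h_n^+=Q_1\cdots Q_{n+1}\delta_{n+2}$, where all factors depend on $n$. We let $n\to\infty$ and let the index $j$ move in one of three ways:
$$\text{(i) $j$ is fixed;}\qquad\text{(ii) $n-j$ is fixed;}\qquad\text{(iii) $\min\{j,n-j\}\to\infty$.}$$
In each case the letters of $\omega^n$, seen from position $j$, stabilize on larger and larger windows, and so do those of $\omega^\infty$. By Lemma \ref{L-orbits} the corresponding terms $x_j$ converge. In case (iii) both limits are the constant solution $x_*\in\QQ_p\la t\ra$ with all letters $+$. Hence $G_j$ converges in all three cases, and in case (iii) its limit is $G_*=g_+'(x_*-bx_*)$.

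The map $Q_{j-1}\mapsto Q_j$ in \eqref{Q} is a $\theta$-contraction of the unit ball. So, up to an error $\theta^r$, $Q_j$ is a continuous function of the last $r$ of the terms $G_1,\dots,G_j$. Therefore $Q_j$ also converges in all three cases. In case (iii) its limit is the fixed point of $Q\mapsto G_*/(1+bG_*Q)$. This fixed point is $\varepsilon(1+O(\theta))$, and we call it $\sigma^{-1}$.

Given $\rho\in(0,1)$, there is thus $r$ such that $\sigma Q_j=1+O(\rho)$ whenever $r\leq j\leq n-r$. The product of all these factors is again $1+O(\rho)$. The remaining factors of $\sigma^nh_n^+$ are fixed in number, and each converges by (i) or (ii). As $\|\sigma^nh_n^+\|$ is constant and $\rho$ is arbitrary, $\sigma^nh_n^+$ is a Cauchy sequence.

The argument for $h_m^-$ is the same, with $\lambda$ the fixed point of $Q\mapsto-bG_*/(1-G_*Q)$.
\end{proof}

The series $\lambda$ and $\sigma$ are the multipliers of the fixed point $(x_*,x_*)$. For $k\geq1$ put
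$$m=Mk,\qquad n=M'k+1,\qquad V_k=V_{\alpha^m,\omega^n}.$$

\begin{claim}\label{C3}
Each $V_k$ has a simple zero $t_k\in\ZZ_p$, and $\{t_k:k\geq1\}$ is dense in $\ZZ_p$.
\end{claim}

\begin{proof}
Let $z_*$ be the critical point of $\Phi_{\alpha^\infty,\omega^\infty}$, and put $R_k=h_m^-(z_*)/h_n^+(z_*)$. Since $p\mid M$, we have $(1+p^\nu t)^M=1+O(\theta)$. Hence
$$\tau:=\lambda^M\sigma^{M'}=\tau_0(1+p^\nu t)^M(1+O(\theta))=\tau_0+O(\theta).$$
By \eqref{h},
\begin{equation}\label{R}
R_k=C_k\tau^k,\qquad C_k:=\sigma\,\frac{\lambda^{-m}h_m^-(z_*)}{\sigma^nh_n^+(z_*)}=1+p^\nu t+O(\theta).
\end{equation}
By Claim \ref{C2}, $C_k$ converges to a series $C=1+p^\nu t+O(\theta)$.

The series $h_m^-$ and $h_n^+$ both have norm $\rho_k=|8\varepsilon^{n+2}|$. This is at most $\theta$ and tends to $0$. Apply Lemma \ref{L-crit} to
$$\Phi_{\alpha^m,\omega^n}=\Phi_{\alpha^\infty,\omega^\infty}+h_m^--h_n^+.$$
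Since $V_{\alpha^\infty,\omega^\infty}=0$, we obtain
\begin{equation}\label{W}
W_k:=\frac{V_k}{p^\nu h_n^+(z_*)}=\frac{R_k-1+O(\rho_k)}{p^\nu}.
\end{equation}
By \eqref{constants} and \eqref{R}, $R_k=\tau_0^k+p^\nu t+O(\theta)$. Thus
$$W_k=t+\frac{\tau_0^k-1}{p^\nu}+O(1/p),\qquad \frac{\tau_0^k-1}{p^\nu}\in\ZZ_p.$$
So $W_k$ is an isometry of $\ZZ_p$ with a unique zero $t_k$, and this zero is simple. It is a simple zero of $V_k$, because $h_n^+(z_*)$ is invertible.

Now fix any $t\in\ZZ_p$. Then $|t-t_k|=|W_k(t)|$, and \eqref{R} and \eqref{W} give
$$p^\nu W_k(t)-\big(C(t)\tau(t)^k-1\big)\to0\qquad(k\to\infty).$$
As $\nu\geq2$, the logarithm is an isometric isomorphism from $1+p^\nu\ZZ_p$ onto $p^\nu\ZZ_p$. Since $|\tau(t)-1|=p^{-\nu}$, every tail of the sequence $\tau(t)^k$ is dense in $1+p^\nu\ZZ_p$. This group contains $C(t)^{-1}$. Therefore $\liminf_k|t-t_k|=0$.
\end{proof}

By Proposition \ref{P-sinks}(b), each $t_k$ is a limit of parameters with sinks whose least periods tend to infinity. So the sets in the statement of Theorem \ref{T1} are dense. They are open because sinks persist.
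\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{TA}}]
The open dense sets of Theorem \ref{T1} have a residual intersection in $\ZZ_p$. For $t$ in it, $f_t$ has sinks of arbitrarily large least period.
\end{proof}

\section{Fat Cantor sets: proof of Theorem \ref{TB}}\label{S4}

Let $K$ and $e$ be as in Theorem \ref{TB}. Put $\theta=|\pi|$ and $L=e+3$. Let $R\subset\cO$ be a set of representatives of $\FF_q^\times$ with $1\in R$. The letters are the pairs $s=(i,j)$ with $0\leq i<L$ and $j\in R$, and we set
$$c_s=\pi^ij,\qquad a_s=\pi^{i+1},\qquad\gamma=\pi^L,\qquad\kappa=\frac1{4\pi}.$$
All letters are inner, and $|c_s-c_{s'}|=\max\{|c_s|,|c_{s'}|\}$ for $s\neq s'$. The discs $c_s+a_s\cO$ are disjoint and cover all of $\cO$ except the small disc $\gamma\cO$.

\subsection{The open set}
Let $\cU$ be the set of H\'enon maps of degree $d$ such that $|b|=\theta^e$ and
\begin{equation}\label{U}
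P(c_s+a_s\xi)=\xi+O(\theta)\quad(s\in S),\qquad P(\gamma z)=\kappa z^2+O(\theta).
\end{equation}
This set is open. Each of its elements is a folded family without parameters.

\begin{lemma}\label{L-runge}
The set $\cU$ is nonempty for all large $d$.
\end{lemma}

\begin{proof}
Take one copy of $K\la\xi\ra$ for each of the discs $c_s+a_s\cO$ and $\gamma\cO$. Map $K[x]$ to the product of these algebras by $x=c_s+a_s\xi$ and $x=\gamma\xi$, and let $\mathcal B$ be the closure of the image. Let $E_i$ be the element equal to $1$ on the discs contained in $\pi^i\cO$ and to $0$ on the others. Thus $E_0=1$.

Suppose that $E_i\in\mathcal B$ and $i<L$. For $j\in R\cup\{0\}$ consider
$$E_i\cdot\big(1-(\pi^{-i}x-j)^{q-1}\big)\in\mathcal B.$$
This element is $1+O(\theta)$ on the discs contained in $\pi^ij+\pi^{i+1}\cO$, and $O(\theta)$ on the others. If $p$ is the residue characteristic, its $p^n$-th powers converge to $1$ on the former and to $0$ on the latter. So $\mathcal B$ contains $E_{i+1}$ and the indicator of each disc with letter $(i,j)$.

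By induction $\mathcal B$ contains the indicator of every disc, and so it is the whole product. Hence some polynomial satisfies \eqref{U}. Adding a small nonzero multiple of $x^d$ gives any larger degree.
\end{proof}

\subsection{A gap lemma}

\begin{lemma}\label{L-gap}
For every $f\in\cU$ there are a past $\alpha$ and a future $\omega$ with $V_{\alpha,\omega}=0$.
\end{lemma}

\begin{proof}
We allow all futures, but only pasts in the two letters $(0,1)$ and $(1,1)$. For a finite word $w$ let $r(w)=\prod_i|a_{w_i}|$. Lemmas \ref{L-diff} and \ref{L-crit} give two exact formulas. If $\omega$ begins with $ws$, and $\omega'$ begins with $ws'$ where $s'\neq s$, then
\begin{equation}\label{future}
|V_{\alpha,\omega}-V_{\alpha,\omega'}|=r(w)\,|c_s-c_{s'}|.
\end{equation}
If $\alpha'$ is obtained from $\alpha$ by changing the letter in position $k+1$, then
\begin{equation}\label{past}
|V_{\alpha,\omega}-V_{\alpha',\omega}|=D_k:=|b|^{k+1}\,r(\alpha_1\cdots\alpha_k).
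\end{equation}
Call $(\alpha,w)$ \emph{good} if $|V_{\alpha,\omega}|\leq r(w)$ for some $\omega$ beginning with $w$. By \eqref{future} this then holds for all such $\omega$. By \eqref{U} and Lemma \ref{L-crit}, every pair with $w$ empty is good. Let $\omega(w)$ be the future formed by $w$ followed by the letter $(L-1,1)$ repeated.

\begin{claim}\label{C4}
If $(\alpha,w)$ is good and no $(\alpha,ws)$ is good, then $|V_{\alpha,\omega(w)}|\leq\theta^{L-1}r(w)$.
\end{claim}

\begin{proof}
We show $|V_{\alpha,\omega(w)}|\leq\theta^ir(w)$ by induction on $i$. It holds for $i=0$. Assume it for some $i\leq L-2$. For each $j\in R$ choose a future $\omega^j$ beginning with $w$ followed by $(i,j)$. By \eqref{future}, the $q$ numbers $V_{\alpha,\omega(w)}$ and $V_{\alpha,\omega^j}$ are at mutual distance $\theta^ir(w)$. They lie in the disc of this radius about $0$, which is the union of $q$ discs of radius $\theta^{i+1}r(w)$. So one of them has absolute value at most $\theta^{i+1}r(w)$. It cannot be any $V_{\alpha,\omega^j}$, since then $(\alpha,ws)$ would be good for $s=(i,j)$.
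\end{proof}

We now show that every good pair $(\alpha,w)$ leads to a good pair with a longer word. We may assume that no $(\alpha,ws)$ is good. Let $k$ be least with $D_k\leq r(w)$. Since $D_0=\theta^e>\theta^{L-1}$ and $D_{i+1}/D_i\geq\theta^{e+2}=\theta^{L-1}$ for all $i$, we have
$$\theta^{L-1}r(w)<D_k\leq r(w).$$
Let $\alpha'$ be as in \eqref{past}. By Claim \ref{C4}, $|V_{\alpha',\omega(w)}|=D_k$. So $(\alpha',w)$ is good but violates the conclusion of Claim \ref{C4}. Hence some $(\alpha',ws)$ is good.

It follows that $\inf|V_{\alpha,\omega}|=0$. The infimum is attained, by compactness and continuity.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{TB}}]
Let $f\in\cU$, and take $\alpha,\omega$ from Lemma \ref{L-gap}. Replacing $P$ by $P+\pi t$ gives a folded family $(f_t)$ contained in $\cU$, with $f_0=f$ and $V_{\alpha,\omega}(0)=0$. Proposition \ref{P-sinks}(a) gives (a).

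The inverse branches of $P+\pi t$ are $g_s(y-\pi t)$. By \eqref{system}, the number $\Delta=\sup_n\|x_n-x_n|_{t=0}\|$ satisfies $\Delta\leq\theta\max\{\Delta,\theta\}$, so $\Delta\leq\theta^2$. Therefore
$$\Phi_{\alpha,\omega}=\Phi_{\alpha,\omega}|_{t=0}+\pi t+O(\theta^2),$$
and Lemma \ref{L-crit} gives $V_{\alpha,\omega}=\pi t+O(\theta^2)$. So the zero at $t=0$ is simple.

Approximate $\alpha$ and $\omega$ by sequences that are eventually equal to $(0,1)$. Then (H) and Proposition \ref{P-sinks}(a) give (b). By Proposition \ref{P-sinks}(b), for each $n$ the maps with a sink of least period at least $n$ are dense in $\cU$. They form an open set, and (c) follows.
\end{proof}

\section{Quadratic maps: proof of Theorem \ref{TC}}\label{S5}

Here $q$ is odd and $P(x)=a-x^2$. The Jacobian is $-b$, so there are no sinks unless $|b|<1$. We assume this from now on.

\begin{proof}[\textbf{Proof of parts (a) and (b)}]
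Let $(x_n)$ be a bounded orbit and $r=\sup|x_n|$. From $x_n^2=a+bx_{n-1}-x_{n+1}$ we get $r^2\leq\max\{|a|,r\}$.

If $|a|>1$, then $r\leq|a|^{1/2}$, and the same equation gives $|x_n|=|a|^{1/2}$ for all $n$. The entry $-2x_n$ of $D\varphi$ is then strictly larger than the other three. So the trace along an orbit of period $N$ has absolute value $|a|^{N/2}>1$, and there is no sink.

Let $|a|\leq1$. Then $r\leq1$. The reduction $(\bar x_n)$ is a two-sided orbit of $\bar P$ in a finite set, so it runs through a cycle. If $(x_n)$ is periodic, its trace reduces to $\prod(-2\bar x_n)$. So it is a sink exactly when the cycle contains $0$.

Conversely, fix a periodic orbit $(\bar x_n)$ of $\bar P$, with lifts $d_n\in\cO$. Put $B_n=(d_n+\pi\cO)\times(d_{n-1}+\pi\cO)$. Since $\varphi(B_n)\subset B_{n+1}$, compactness gives an orbit with this reduction. There are two cases.

\medskip\noindent\textbf{Case 1:} the cycle contains $0$. The difference of two orbits with this reduction satisfies
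$$\delta_{n+1}=-(x_n+x_n')\delta_n+b\delta_{n-1}.$$
Let $\Delta=\sup|\delta_n|$. If $\bar x_n=0$, then $|\delta_{n+1}|\leq|\pi|\Delta$, and this bound passes to all later indices. Such $n$ occur arbitrarily far in the past, so $\Delta=0$. The orbit is therefore unique, hence periodic, hence a sink. At most one cycle contains $0$, and (a) follows.

\medskip\noindent\textbf{Case 2:} the cycle avoids $0$. Let $\mathcal D_n$ be the set of series $d_n+O(|\pi|)$ in $K\la\xi\ra$. As $2d_n$ is a unit, $P$ maps $\mathcal D_n$ isometrically onto $\mathcal D_{n+1}$. Given $x\in\prod_{n<0}\mathcal D_n$, define $x'$ in the same product recursively by
$$x_0'=d_0+\pi\xi,\qquad P(x_n')=x_{n+1}'-bx_{n-1}\quad(n=-1,-2,\dots).$$
The map $x\mapsto x'$ is a $|b|$-contraction, so it has a unique fixed point. The same is true when $\xi$ is replaced by an element of $\cO$. Hence
$$J(\varphi)\cap B_0=\{(d_0+\pi\xi,\;x_{-1}(\xi)):\xi\in\cO\}.$$
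This is an analytic disc. It projects isometrically onto $d_0+\pi\cO$, so it has Hausdorff dimension $1$.

\medskip
If $|a|<1$, then $\bar P$ fixes $-1$, so Case 2 occurs. This proves (b).
\end{proof}

For the last part we lift a cycle through the powers of $p$, a standard method in one variable; see \cite{AK}.

\begin{proof}[\textbf{Proof of part (c)}]
We have $\bar a=-1/4$, so $\bar P$ fixes $-1/2$. Thus $\varphi(B)\subset B$, and $\Lambda=J(\varphi)\cap B$ is a disc as in Case 2. Write $a+(1-b)^2/4=pc$, with $c\equiv1\pmod p$, and $x_n=(b-1)/2+p\xi_n$. Then \eqref{rec} becomes
$$\xi_{n+1}-\xi_n=c-b(\xi_n-\xi_{n-1})-p\xi_n^2.$$
On $\Lambda$ each $\xi_n$ is a series in $\xi=\xi_0$ with coefficients in $\ZZ_p$. The congruences below are coefficientwise. Taking $n=-1$ gives $\xi_0-\xi_{-1}\equiv c\pmod p$. So $\varphi$ acts on $\Lambda$ by a series
$$T(\xi)\equiv\xi+c(1-b)-p\xi^2\pmod{p^2}.$$
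In particular $T^i(\xi)\equiv\xi+i\pmod p$. Summing the increments over $0\leq i<p$ gives
$$T^p(\xi)\equiv\xi+pu\pmod{p^2},\qquad u=1-\sum_{i=0}^{p-1}i^2.$$
Here $u$ is a unit: $u\equiv1\pmod p$ for $p\geq5$, and $u=-4$ for $p=3$.

Suppose that $U=T^{p^k}$ equals $\xi+p^ku+p^{k+1}H(\xi)$, with $k\geq1$ and $\|H\|\leq1$. Then
$$U^p(\xi)=\xi+p^{k+1}u+p^{k+1}\sum_{i=0}^{p-1}H(U^i(\xi)).$$
The $p$ terms of the sum are congruent modulo $p$, so the sum is divisible by $p$. By induction, $T^{p^k}(\xi)\equiv\xi+p^ku\pmod{p^{k+1}}$ for all $k\geq1$.

Thus on $\ZZ/p^k\ZZ$ the map $T^{p^k}$ is the identity, while $T^{p^{k-1}}$ has no fixed point. So $T$ is a single cycle modulo every $p^k$, and $n\mapsto T^n(0)$ extends to a conjugacy between $x\mapsto x+1$ on $\ZZ_p$ and $T$. In particular all orbits in $\Lambda$ equidistribute to its unique invariant probability measure.

Finally, the compact sets $\varphi^n(B)$ decrease to $\Lambda$, and $\varphi$ is $1$-Lipschitz on $B$. So for every $\delta>0$, each orbit in $B$ eventually stays within $\delta$ of an orbit in $\Lambda$. It therefore equidistributes to the same measure.
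\end{proof}

\begin{remark}
One cannot require in general that the minimal attractor be all of $J(\varphi)$, as it is in the $3$-adic example of \cite{ADP}. Over $\FF_5$, the point $0$ is periodic for $\bar a=0,1,4$. For $\bar a=2$ the fixed point $1$ has multiplier $3$, and for $\bar a=3$ the cycle $\{2,4\}$ has multiplier $2$. A cycle with multiplier other than $1$ lifts to a periodic orbit of $\varphi$, by Hensel's lemma. So over $\QQ_5$ the set $J(\varphi)$ contains a periodic orbit whenever $|a|\leq1$ and $|b|<1$.
\end{remark}

\end{document}
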